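\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\newcommand\CC{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
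\newcommand\VV{\mathbb{V}}
\newcommand\EE{\mathbb{E}}
\newcommand\M{\mathcal{M}}
\newcommand\Y{\mathcal{Y}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\sC{\mathscr{C}}
\newcommand\cc{\mathfrak{c}}
\newcommand\bs[1]{\mathbf{s}_{\langle #1\rangle}}

\begin{document}
\title{Katz--Sarnak expansions for curves over finite fields beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bergstr\"om, Howe, Lorenzo Garc\'ia and Ritzenthaler found the first two terms in the expansion, in powers of $q^{-1/2}$, of the moments of the trace of Frobenius on curves of genus $g$ over $\F_q$. We determine all the terms of order at most $g/2-3$, for all moments at once. Uniform homological stability is known to reach order about $g/4$, and it cannot pass $g/3$. We show that beyond this point the stable cohomology of $\M_g$ gives the wrong coefficients, and that the right ones are obtained by subtracting an explicit reflected term. The expansion extends to sufficiently smooth test functions. This proves, in the sense of distributions, the conjecture of the same authors on the asymmetry of the trace.
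\end{abstract}

\maketitle

\section{Introduction}

A curve $C$ of genus $g\geq3$ over $\F_q$ (always smooth, projective and geometrically irreducible) has a normalized Frobenius class $\theta_C$ in $\USp_{2g}$. Katz and Sarnak \cite{KS} proved that these classes become equidistributed for the Haar measure $m_g$ as $q$ grows. The deviation from this limit is recorded by the sums
\[
S_n(q,\M_g)=\sum_{C}\frac{(q+1-\#C(\F_q))^n}{\#\Aut_{\F_q}(C)},
\]
taken over the $\F_q$-isomorphism classes of curves of genus $g$. Let $V$ be the standard representation of $\USp_{2g}$, and let $d_{n,\lambda}$ be the multiplicity in $V^{\otimes n}$ of the irreducible representation $V_\lambda$. The main theorem of Bergstr\"om, Howe, Lorenzo Garc\'ia and Ritzenthaler \cite[Thm.~2.3]{BHLR} states that
\begin{equation}\label{eq:BHLR}
\frac{S_n(q,\M_g)}{q^{3g-3+n/2}}=d_{n,(0)}-d_{n,(1,1,1)}\,q^{-1/2}+O(q^{-1}).
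\end{equation}

The term in $q^{-k/2}$ comes from the groups $H^k(\M_g,\VV_\lambda)$, where $\VV_\lambda$ is the local system attached to $V_\lambda$. To treat every $n$ one must know these groups for every $\lambda$. In \cite[Rem.~2.6]{BHLR} it is proposed to continue \eqref{eq:BHLR} using their stable values, which are known by \cite{Loo,MW}. This needs a stable range independent of $\lambda$. Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} proved such a range, which covers $k$ up to about $g/4$. They also observed that no such range can have slope greater than $1/3$, because $\VV_{(1^{3k})}$ has stable cohomology in degree $k$ but does not exist in genus less than $3k$. On the related Torelli groups, Minahan and Putman \cite{MP} computed the second rational homology for $g\geq6$. Gaifullin \cite{Gai} recently proved that the homology is finitely generated in degrees $k\leq g-2$, together with results on algebraicity and representation stability.

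In this paper we go past the range where stability can hold. Theorem~\ref{th:main} computes $H^k(\M_g,\VV_\lambda)$, with its Frobenius eigenvalues, for all $\lambda$ and all $k\leq g/2-3$. It gives
\[
\frac{S_n(q,\M_g)}{q^{3g-3+n/2}}=\sum_{k\leq g/2-3}(-1)^k\,\cc_{k,n}(g)\,q^{-k/2}+O_g\bigl((2g)^n\,q^{1-\lfloor g/2\rfloor/2}\bigr)
\]
with explicit integers $\cc_{k,n}(g)$. Once $3k\geq g+2$ these are in general \emph{smaller} than the stable coefficients. The correction is simple to describe: from the stable Betti number of $\lambda$ one subtracts that of the partition obtained by changing the length $l$ of the first column of $\lambda$ to $2g+2-l$. The idea that the degeneration of symplectic representations in low genus forces relations among tautological classes goes back to Morita \cite{Mor}; see also \cite{PTY}. The point here is that in our range the subtraction accounts for everything. There are no further relations and no unstable classes.

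The proof is in Section~\ref{sec:proof}. Skew Howe duality assembles the twisted homology of all the mapping class groups into one algebra over the homogeneous coordinate ring of a Lagrangian Grassmannian. The stable homology becomes a vector bundle on this variety, and we show that the homology in genus $g$ is the space of sections of its $g$th twist. The topological input is a connectivity theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}, which was also used in \cite{MPPRW}. Coefficients in exterior algebras were used in \cite{BDPW} to study moments of $L$-functions. The link between Bott's theorem and the modification of symplectic characters appears in \cite{SSW}.

In Section~\ref{sec:smooth} we pass from polynomials to test functions of finite smoothness. This extends \cite[Thm.~3.1]{BHLR} and proves \cite[Conj.~5.5]{BHLR} for such functions. We do not obtain that conjecture for all continuous functions. Nor do we reach degree $2g/3$, the end of the stable range for constant coefficients, which we regard as the natural goal (Conjecture~\ref{conj}). For $g\leq9$ our expansion has only the two terms of \eqref{eq:BHLR}, and what is gained there is the uniformity in $n$ and the larger class of test functions.

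\section{Expansions of sums of powers of traces}\label{sec:main}

For a partition $\lambda$ we write $|\lambda|$ for its size, $l(\lambda)$ for its length, $\lambda'$ for its conjugate and $s_\lambda$ for its Schur function. If $l(\lambda)\leq g$, then $\chi_\lambda$ is the character of $V_\lambda$. We give $e_n$ degree $n$ in the ring $\Z[e_1,e_2,\ldots]$ and put $e_0=1$. Elements of this ring are viewed as class functions on $\USp_{2g}$ by sending $e_n$ to the character of $\bigwedge^nV$.

The \emph{universal symplectic characters} $\bs\lambda$ are defined for all partitions by the identity
\begin{equation}\label{eq:Littlewood}
\sum_\lambda\bs\lambda\,s_{\lambda'}(t_1,t_2,\ldots)=\prod_{i\leq j}(1-t_it_j)\prod_i\Bigl(\sum_{n\geq0}e_nt_i^n\Bigr).
\end{equation}
They form a basis of $\Z[e_1,e_2,\ldots]$, and $\bs\lambda$ has degree $|\lambda|$; see \cite{KT}. For $l(\lambda)\leq g$, let $\lambda^*$ be obtained by lengthening the first column of $\lambda$ to $2g+2-l(\lambda)$. Then on $\USp_{2g}$ we have
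\begin{equation}\label{eq:modification}
\bs\lambda=\chi_\lambda,\qquad \bs{\lambda^*}=-\chi_\lambda,\qquad \bs\nu=0\quad\text{if }l(\nu)=g+1.
\end{equation}
These classical rules are recovered in the proof of Lemma~\ref{lem:char}. They cover every partition of size at most $2g+2$.

\begin{definition}
Define integers $\psi_{k,\lambda}$ by
\begin{equation}\label{eq:psi}
\sum_{k,\lambda}\psi_{k,\lambda}\,z^k\,s_{\lambda'}(t_1,t_2,\ldots)=\prod_{i\geq1}\ \prod_{\substack{|\beta|\leq i+2\\ |\beta|\equiv i\bmod2}}\frac1{1-z^it^\beta},
\end{equation}
where $t^\beta$ runs over the monomials in the $t_j$ and $|\beta|$ is the degree. Put $\Psi_k=\sum_\lambda\psi_{k,\lambda}\bs\lambda$, and define $\Phi_k=\sum_\lambda\phi_{k,\lambda}\bs\lambda$ by
\[
\sum_{k\geq0}\Phi_kz^k=\frac{\sum_{k\geq0}\Psi_kz^k}{(1-z^2)(1+e_1z+z^2)}.
\]
Finally, put $\cc_{k,n}(g)=\int e_1^n\,\Phi_k\,dm_g$.
\end{definition}

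None of $\Psi_k$, $\Phi_k$, $\phi_{k,\lambda}$ depends on $g$. Both $\Psi_k$ and $\Phi_k$ have degree $3k$, with the same part of top degree, and $\phi_{k,(1^{3k})}=1$. The first values are
\[
\Phi_0=1,\qquad\Phi_1=\bs{1^3},\qquad\Phi_2=1+\bs{1^2}+\bs{1^4}+\bs{1^6}+\bs{2^2,1^2}.
\]
For a class function $F$ on $\USp_{2g}$ we write
\[
\EE_q(F)=\frac1{q^{3g-3}}\sum_C\frac{F(\theta_C)}{\#\Aut_{\F_q}(C)},
\]
so that $\EE_q(e_1^n)=S_n(q,\M_g)/q^{3g-3+n/2}$. The $\ell$-adic local system $\VV$ is the first cohomology of the universal curve, and $\VV_\lambda$ is the summand of $\VV^{\otimes|\lambda|}$ corresponding to $V_\lambda$. Frobenius means the geometric Frobenius.

\begin{theorem}\label{th:main}
Let $g\geq3$ and $K=\max(1,\lfloor g/2\rfloor-3)$. The implied constants below depend only on $g$.
\begin{enumerate}
\item\label{it:coh} For every $k\leq K$, every $\lambda$ with $l(\lambda)\leq g$ and every $q$,
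\[
\dim H^k(\M_g\otimes\overline\F_q,\VV_\lambda)=\int\chi_\lambda\Phi_k\,dm_g=\phi_{k,\lambda}-\phi_{k,\lambda^*}.
\]
This group vanishes if $k+|\lambda|$ is odd, and all its Frobenius eigenvalues equal $q^{(k+|\lambda|)/2}$.
\item\label{it:char} For every $\lambda$ with $l(\lambda)\leq g$,
\[
\EE_q(\chi_\lambda)=\sum_{k=0}^K(-1)^kq^{-k/2}\int\chi_\lambda\Phi_k\,dm_g+O\bigl(\dim V_\lambda\cdot q^{-(K+1)/2}\bigr).
\]
\item\label{it:mom} For every $n\geq0$,
\[
\frac{S_n(q,\M_g)}{q^{3g-3+n/2}}=\sum_{k=0}^K(-1)^k\,\cc_{k,n}(g)\,q^{-k/2}+O\bigl((2g)^n\,q^{-(K+1)/2}\bigr),
\]
and $\cc_{k,n}(g)=\sum_\lambda d_{n,\lambda}(\phi_{k,\lambda}-\phi_{k,\lambda^*})$ for $k\leq K$.
\item\label{it:unstable} The number $\phi_{k,\lambda}$ is the stable dimension of $H^k(\M_g,\VV_\lambda)$. If $(g+2)/3\leq k\leq K$, then $\cc_{k,n}(g)$ is strictly smaller than the stable coefficient $\sum_\lambda d_{n,\lambda}\phi_{k,\lambda}$ for all $n\geq2g+2-3k$ with $n\equiv k\bmod2$.
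\end{enumerate}
\end{theorem}

We deduce this from a statement about the mapping class group $\Gamma_g$ of a surface of genus $g$ with one boundary component. Write $V(g)$ for the first complex homology of this surface. The inclusions $\Gamma_g\subset\Gamma_{g+1}$ and $V(g)\subset V(g+1)$ give the \emph{stabilization maps} on homology.

\begin{theorem}\label{th:top}
Suppose that $g\geq2k+6$.
\begin{enumerate}
\item\label{it:inj} For all $n\geq0$ and $g'\geq g$, the map $H_k(\Gamma_g;V(g)^{\otimes n})\to H_k(\Gamma_{g'};V(g')^{\otimes n})$ is injective.
\item\label{it:dim} For all $\lambda$ with $l(\lambda)\leq g$, we have $\dim H_k(\Gamma_g;V_\lambda)=\int\chi_\lambda\Psi_k\,dm_g$.
\end{enumerate}
\end{theorem}

Both theorems use the stable cohomology of $\Gamma_g$, which we now recall. Let $\Y_g$ be the moduli stack of curves with a marked point and a nonzero tangent vector at that point. Over $\CC$ it is a classifying space for $\Gamma_g$. Let $\pi\colon\mathcal C\to\Y_g$ be the universal curve and $e$ the Euler class of its relative tangent bundle. There is a unique class $\varepsilon\in H^1(\mathcal C,\pi^*\VV^\vee)$ that restricts to the identity on the fibres and to zero on the marked section. The twisted Miller--Morita--Mumford classes are
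\[
\kappa_{j,n}=\pi_*(e^j\varepsilon^{\otimes n})\in H^{2j+n-2}\bigl(\Y_g,(\VV^\vee)^{\otimes n}(j-1)\bigr).
\]
They are alternating in the $n$ tensor factors. We only use those with $2j+n\geq2$ and $(j,n)\neq(1,0)$, and these are compatible with restriction from $\Gamma_{g+1}$ to $\Gamma_g$. The next theorem is due to Kawazumi \cite[Thm.~1.B]{Kaw}, building on \cite{Loo} and combined with \cite{MW}; see also \cite{KRW}.

\begin{theorem}\label{th:Kaw}
If $g$ is large in terms of $k$ and $n$, then $H^k(\Gamma_g;V(g)^{\otimes n})$ has as a basis the products of degree $k$ of the form $\kappa\cdot\prod_I\kappa_{j_I,\#I}$. Here $\kappa$ is a monomial in the $\kappa_{j,0}$, the sets $I$ are the blocks of a partition of $\{1,\ldots,n\}$, and $\kappa_{j_I,\#I}$ occupies the tensor factors indexed by $I$.
\end{theorem}

\begin{proof}[Proof of Theorem~\textup{\ref{th:main}}, assuming Theorem~\textup{\ref{th:top}}]
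The stacks $\M_g$ and $\M_{g,1}$ are complements of relative normal crossings divisors in smooth proper stacks over $\Z$, and $\Y_g$ is a $\mathbb G_m$-bundle over $\M_{g,1}$. Hence, for each $p\neq\ell$, their cohomology with coefficients in $\VV^{\otimes n}$ is the same over $\overline\F_p$ as over $\CC$, compatibly with products and pushforwards \cite{SGA7}.

For $k\leq1$, statement \eqref{it:coh} is the consequence of the work of Johnson and Hain that is established in the proof of \cite[Thm.~2.3]{BHLR}. So we may assume that $g\geq2K+6$. Say that a stack is \emph{pure up to degree $K$} if, for all $n$ and all $k\leq K$, its $k$th cohomology with coefficients in $\VV^{\otimes n}$ vanishes when $k+n$ is odd and has no Frobenius eigenvalue other than $q^{(k+n)/2}$.

By the dual of Theorem~\ref{th:top}\eqref{it:inj}, the products in Theorem~\ref{th:Kaw} span $H^k(\Y_g,\VV^{\otimes n})$ for $k\leq K$. The class $\varepsilon$ is fixed by Frobenius because it is unique, so $\kappa_{j,n}$ is fixed too. As $\VV^\vee=\VV(1)$, the corresponding class in $H^k(\Y_g,\VV^{\otimes n})$, where $k=2j+n-2$, has eigenvalue $q^{n+j-1}=q^{(k+n)/2}$. Thus $\Y_g$ is pure up to degree $K$.

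Now consider the Gysin sequence
\[
H^{k-2}(\M_{g,1},\VV^{\otimes n})(-1)\to H^k(\M_{g,1},\VV^{\otimes n})\to H^k(\Y_g,\VV^{\otimes n}).
\]
By induction on $k$, the stack $\M_{g,1}$ is pure up to degree $K$. By parity the sequence is then short exact for $k\leq K$. The Leray spectral sequence of $\M_{g,1}\to\M_g$ degenerates, so $H^k(\M_{g,1},\VV_\lambda)$ is the direct sum of $H^k(\M_g,\VV_\lambda)$, $H^{k-1}(\M_g,\VV\otimes\VV_\lambda)$ and $H^{k-2}(\M_g,\VV_\lambda)(-1)$. In particular $\M_g$ is pure up to degree $K$.

Put $b(\chi_\lambda)=\sum_{k\leq K}z^k\dim H^k(\M_g,\VV_\lambda)$, and extend $b$ linearly over $\Z[z]/(z^{K+1})$. Define $b_\Y$ in the same way from $\Y_g$. The previous paragraph shows that
\[
b_\Y(F)=b\bigl((1-z^2)(1+e_1z+z^2)F\bigr)
\]
for every virtual character $F$. The factor in front of $F$ is invertible modulo $z^{K+1}$, and $b_\Y(F)=\sum_{k}z^k\int F\Psi_k\,dm_g$ by Theorem~\ref{th:top}\eqref{it:dim}. Therefore $b(F)=\sum_{k}z^k\int F\Phi_k\,dm_g$. Since $\Phi_k$ has degree $3k\leq2g+2$, the rules \eqref{eq:modification} finish the proof of \eqref{it:coh}.

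By the trace formula and Poincar\'e duality \cite{Sun}, $\EE_q(\chi_\lambda)$ is the sum of $(-1)^kq^{|\lambda|/2}\alpha^{-1}$ over all $k$ and all Frobenius eigenvalues $\alpha$ on $H^k(\M_g\otimes\overline\F_q,\VV_\lambda)$. By Deligne's theorem \cite{Del} we have $|\alpha|\geq q^{(k+|\lambda|)/2}$. The mapping class group of a closed surface has a subgroup of finite index with a finite classifying space, so the total number of eigenvalues is $O(\dim V_\lambda)$. This gives \eqref{it:char}. Statement \eqref{it:mom} follows because $\sum_\lambda d_{n,\lambda}\dim V_\lambda=(2g)^n$.

The first assertion of \eqref{it:unstable} is \eqref{it:coh} for $g$ large. In particular $\phi_{k,\lambda}\geq0$ for all $\lambda$. If $3k\geq g+2$ and $k\leq K$, then $\lambda=(1^{2g+2-3k})$ has length at most $g$ and $\lambda^*=(1^{3k})$. So $\phi_{k,\lambda^*}=1$, while $d_{n,\lambda}>0$ for the stated values of $n$.
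\end{proof}

\begin{example}
The first case of \eqref{it:unstable} is $g=22$ and $k=8$. The only partition of size at most $24$ and length at least $24$ is $(1^{24})=(1^{22})^*$, and $d_{22,(1^{22})}=1$. Hence the coefficient of $q^{-4}$ in the normalized sum $S_{22}(q,\M_{22})$ is exactly one less than stable cohomology predicts.
\end{example}

\section{Mapping class groups and the Lagrangian Grassmannian}\label{sec:proof}

In this section we prove Theorem~\ref{th:top}. Fix $r\geq2$, and let $G=\Sp_{2r}(\CC)$, with diagonal torus $T$. We write $W_\alpha$ for the irreducible representation of $G$ of highest weight $\alpha\in\Z^r$, and put $\rho=(r,\ldots,2,1)$. Let
\[
F_g=\textstyle\bigwedge\bigl(V(g)\otimes\CC^r\bigr).
\]
The group $G$ acts on $F_g$ and commutes with $\Sp_{2g}$. Its Lie algebra is generated by multiplication by, and contraction with, the $\Sp_{2g}$-invariant elements of degree $2$. The summand $\bigotimes_i\bigwedge^{\beta_i}V(g)$ has weight $(g,\ldots,g)-\beta$. The isomorphism $F_g\otimes F_h\cong F_{g+h}$ is $G$-equivariant, because the symplectic form of an orthogonal sum is the sum of the two forms. Skew Howe duality \cite[\S3.8]{Howe} states that
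\begin{equation}\label{eq:Howe}
F_g=\bigoplus_{l(\mu)\leq g,\ \mu_1\leq r}V_\mu\otimes W_{\mu^\dagger},\qquad\text{where }\mu^\dagger=(g-\mu'_r,\ldots,g-\mu'_1).
\end{equation}
We use the notation $\lambda^\dagger$ for every partition with $\lambda_1\leq r$, whatever its length.

Let $X$ be the Lagrangian Grassmannian of $G$. Its homogeneous coordinate ring
\[
R=\bigoplus_{g\geq0}H^0(X,\cO(g))=\bigoplus_{g\geq0}W_{(g,\ldots,g)}
\]
is Koszul \cite[\S3.5]{BK}. Let $\sigma\in R_1$ be a highest weight vector. The affine space $\{\sigma\neq0\}\subset X$ contains a unique $T$-fixed point $x_0$.

Every $G$-equivariant coherent sheaf on $X$ is a vector bundle. We simply call these sheaves \emph{bundles}. They form an abelian category in which the tensor product is exact. The \emph{weights} of a bundle are the weights of $T$ on its fibre at $x_0$; for instance $\cO(1)$ has weight $(1,\ldots,1)$. The irreducible bundles $\cL_\alpha$ correspond to the irreducible representations of $\GL_r$, with highest weights $\alpha_1\geq\dots\geq\alpha_r$. By Bott's theorem \cite{Bott}, $\cL_\alpha$ has no cohomology unless $\alpha+\rho=w(\gamma+\rho)$ for some dominant $\gamma$ and some $w$ in the Weyl group of $G$. In that case its cohomology is $W_\gamma$, placed in degree
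\[
\operatorname{length}(w)=\#\{i\leq j:(\alpha+\rho)_i+(\alpha+\rho)_j<0\}.
\]
We call a bundle \emph{acyclic} if it has no cohomology in positive degree, and \emph{nonnegative} if all entries of all its weights are nonnegative.

\begin{lemma}\label{lem:char}
Let $\lambda_1,\mu_1\leq r$ and $l(\mu)\leq g$. The multiplicity of $W_{\mu^\dagger}$ in $\sum_j(-1)^jH^j(X,\cL_{\lambda^\dagger})$ equals $\int\bs\lambda\chi_\mu\,dm_g$.
\end{lemma}

\begin{proof}
Let $x_1,\ldots,x_r$ be the coordinates on $T$, put $t_i=x_i^{-1}$, and let $\ch\cL_\alpha$ be the character of the fibre at $x_0$. Multiply the character of \eqref{eq:Howe} by $\prod_{i\leq j}(1-t_it_j)$. Apply \eqref{eq:Littlewood} on the left and Weyl's character formula on the right. The result is
\[
\sum_{\lambda_1\leq r}\bs\lambda\,\ch\cL_{\lambda^\dagger}=\sum_\mu\chi_\mu\sum_w\sgn(w)\,\ch\cL_{w(\mu^\dagger+\rho)-\rho},
\]
where $w$ runs over the elements for which $w(\mu^\dagger+\rho)$ is decreasing. So $\bs\lambda=\sgn(w)\chi_\mu$ if $\lambda^\dagger+\rho=w(\mu^\dagger+\rho)$ for some $\mu$ as in \eqref{eq:Howe}, and $\bs\lambda=0$ otherwise. The lemma now follows from Bott's theorem. Taking for $w$ the identity or the change of sign of the last coordinate gives \eqref{eq:modification}.
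\end{proof}

The next lemma is the step that takes us beyond slope $1/3$. It will be applied to the bundle formed by the first homology groups, which becomes nonnegative after a twist by $3$, but which we shall only twist by $2$.

\begin{lemma}\label{lem:acyclic}
Let $\cE$ be a bundle whose weights have the form $(2,\ldots,2)-\beta$, with all $\beta_i\geq0$ and $|\beta|\leq3$. Suppose that $\cE$ is a quotient of $W\otimes\cO$, where $W$ is a finite-dimensional representation of $G$ with weights in $[-2,2]^r$. Then $\cE^{\otimes a}\otimes\cD$ is acyclic for every $a\geq0$ and every nonnegative bundle $\cD$.
\end{lemma}

\begin{proof}
Bott's theorem, applied to the composition factors of a bundle $\cF$, gives two facts.
\begin{itemize}
\item[(a)] If every weight $\alpha$ of $\cF$ has $\alpha_i\geq-1$ for all $i$, then $\cF$ is acyclic.
\item[(b)] If every weight $\alpha$ of $\cF$ has $\alpha_i+\alpha_j\geq-3$ for all $i\neq j$, then $H^m(X,\cF)=0$ for $m\geq2$.
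\end{itemize}
Indeed, in case (b) the only pair that can contribute to the length of $w$ is $(r,r)$, and in case (a) there is none.

Fact (a) settles $a=0$ and $a=1$. Suppose that $a\geq1$ and that $\cF=\cE^{\otimes a}\otimes\cD$ is acyclic. The weights of $\cF$ satisfy $\alpha_i+\alpha_j\geq1$ for $i\neq j$, since those of $\cE$ do. Let $\mathcal J$ be the kernel of $W\otimes\cO\to\cE$. Its weights satisfy $\alpha_i+\alpha_j\geq-4$, so (b) applies to $\mathcal J\otimes\cF$. For $m\geq1$ we obtain $H^m(X,\cE\otimes\cF)\cong H^{m+1}(X,\mathcal J\otimes\cF)=0$.
\end{proof}

We now bring in the mapping class groups. Let $\sC$ be the category of graded rational $G$-modules $M=\bigoplus_{g\geq0}M_g$, with an additional parity grading, such that the weights of $M_g$ lie in $[-g,g]^r$. We call $g$ the \emph{genus}, and reserve the word \emph{degree} for the homological degree in a complex. The sign rule uses the sum of the degree and the parity. Then $\sC$ is a semisimple tensor category over $\CC$. It contains $F_g$, placed in genus $g$ and given the parity of the exterior algebra.

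\begin{proposition}\label{prop:model}
There is a commutative differential graded algebra $A=(\Sym U,\partial)$ in $\sC$ such that
\[
H_k(A)=\bigoplus_{g\geq0}H_k(\Gamma_g;F_g),
\]
with the product induced by the maps $\Gamma_g\times\Gamma_h\to\Gamma_{g+h}$. The space of generators of degree $d\geq0$ is finite-dimensional and lies in genera $1\leq g\leq d+1$.
\end{proposition}

\begin{proof}
The groupoid $\coprod_g\Gamma_g$ is braided monoidal under boundary connected sum, and $g\mapsto F_g$ is a braided monoidal functor to $\sC$. Hence $\mathbf C=\bigoplus_{g\geq1}C_*(\Gamma_g;F_g)$ is a non-unital $E_2$-algebra in complexes in $\sC$. Let $Z(g)$ be the semisimplicial set with $p$-simplices
\[
\coprod_{g_0+\dots+g_{p+1}=g,\ g_i\geq1}\Gamma_g/(\Gamma_{g_0}\times\dots\times\Gamma_{g_{p+1}}).
\]
It is $(g-3)$-connected \cite[\S3]{GKRW}. By Shapiro's lemma and the isomorphisms $F_{g_0}\otimes\dots\otimes F_{g_{p+1}}\cong F_g$, the genus $g$ part of the bar construction of $\mathbf C$ is $C_*\bigl(\Gamma_g;\widetilde C_{*-2}(Z(g))\otimes F_g\bigr)$. This has no homology below degree $g$. So the $E_1$-homology of $\mathbf C$ vanishes in genus $g$ and degree $d$ whenever $d<g-1$. By \cite[Thms.~13.7 and~14.4]{GKRWcell} the same holds for its $E_2$-homology. (This assertion does not involve the action of $G$. Our sign rule becomes the usual one if the exterior degree is added to the homological degree.)

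The operad of chains on $E_2$ is formal \cite{Tam}. Hence $\mathbf C$ corresponds, functorially, to a differential graded Gerstenhaber algebra with the same homology algebra and the same derived indecomposables \cite{Hin}. Take a minimal model of this algebra, making all choices in the semisimple category $\sC$. It is a free Gerstenhaber algebra on the $E_2$-homology of $\mathbf C$. Its generators are finite-dimensional in each genus and degree, because the groups $H_k(\Gamma_g;F_g)$ are.

As a commutative algebra, a free Gerstenhaber algebra is free on the iterated brackets of its generators. The bracket is additive in both $g$ and $d+1$, so it preserves the inequality $g\leq d+1$. Forgetting the bracket and adjoining a unit, we obtain $A$.
\end{proof}

\begin{lemma}\label{lem:low}
We have $H_0(A)=R$, and multiplication by $\sigma$ on $H_k(A)$ is the stabilization map. The $R$-module $H_1(A)$ is generated in genus at most $2$.
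\end{lemma}

\begin{proof}
The group $\Sp_{2g}(\Z)$ is Zariski dense in $\Sp_{2g}$, so \eqref{eq:Howe} gives $H_0(A)_g=W_{(g,\ldots,g)}$. A highest weight vector is the class of $1\in F_g$, which is the $g$th power of the class $\sigma$ of $1\in F_1$. So $H_0(A)$ is the quotient of $\Sym R_1$ by all but its Cartan components, and this is $R$. The assertion about $\sigma$ is clear.

Let $g\geq3$. Then $H_1(\Sp_{2g}(\Z);F_g)=0$ by Borel's theorem \cite[Thm.~2]{Tsh}. Therefore $H_1(\Gamma_g;F_g)$ is spanned by classes $[\tau]\otimes v$ with $\tau$ in the Torelli group and $v\in F_g$. By Johnson \cite{Joh}, the Torelli group is generated by the $\Gamma_g$-conjugates of a single bounding pair map $\tau_0\in\Gamma_2$. So the classes $[\tau_0]\otimes(v_1\otimes v_2)$ with $v_1\in F_2$ and $v_2\in F_{g-2}$ already span. Each of them is the product of an element of $H_1(A)_2$ and an element of $R_{g-2}$.
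\end{proof}

The homology of $A$ consists of $R$-modules, but we have no action of $R$ on $A$ itself. We get around this with a derived version of the filtration by the powers of the kernel of $A\to R$. For $i\geq0$ let $P_i$ be the representation of $T$ with the following weights, each occurring once. They are the $-\beta$, with all $\beta_j\geq0$, such that $|\beta|=2$ if $i=0$, and $|\beta|\leq i+2$ and $|\beta|\equiv i\bmod2$ if $i\geq1$. We place $P_i$ in genus $0$ and degree $i$, and give it the parity of $i$.

\begin{proposition}\label{prop:N}
There is a complex $N=(\dots\to N_2\to N_1\to0)$ of finitely generated free $R$-modules in $\sC$ with the following properties.
\begin{enumerate}
\item\label{N:gen} The generators of $N_i$ lie in genus at most $\min(2i,i+2)$.
\item\label{N:ss} There is a $G$-equivariant spectral sequence of graded $R$-modules, finite in each genus,
\[
E^1_k=\bigoplus_{m\geq0}H_k(\Sym^m_RN)\ \Longrightarrow\ H_k(A),
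\]
whose differentials lower $k$ by one.
\item\label{N:stable} For $i\geq1$ there is a $T$-equivariant isomorphism $H_i(N)[\sigma^{-1}]\cong R[\sigma^{-1}]\otimes P_i$. The spectral sequence degenerates at $E^1$ after $\sigma$ is inverted.
\end{enumerate}
\end{proposition}

\begin{proof}
Factor $A\to R$ as $A\subset B=A\otimes\Sym U'\xrightarrow{\sim}R$, by minimally adjoining generators that kill the homology in positive degree \cite[\S7.2]{Avr}. Then $U'$ lies in degrees at least $2$, and $U'_2$ is a space of minimal generators of $H_1(A)$. By Lemma~\ref{lem:low}, $U'_2$ lies in genus at most $2$. The linear part of the differential makes $U\oplus U'$ a complex with subcomplex $U$. By minimality the quotient $U'$ has zero differential, so we have an exact sequence
\[
H_d(U\oplus U')\to U'_d\to H_{d-1}(U).
\]
The first term is the space of generators of degree $d$ in a minimal model of $R$. The free algebra on the suspension of these generators is $\Tor^R(\CC,\CC)$. As $R$ is Koszul, the first term therefore lies in genus $d+1$. The last term lies in genus at most $d$. Hence $U'_d$ is finite-dimensional and lies in genus at most $d+1$.

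Let $D=B\otimes\Sym(\delta U')$ be the de Rham algebra of $B$ over $A$. Here $\delta u$ has degree one less than $u$, and the total differential is $\partial+\delta$. The algebra $D$ is free over $A$ on $U'$ and $(\partial+\delta)U'$, so $A\to D$ is a quasi-isomorphism. Filter $D$ by the number of factors $\delta u$. The graded pieces are the complexes of free $B$-modules $B\otimes\Sym^m(\delta U')$. Put
\[
N=R\otimes_B(B\otimes\delta U'),\qquad\text{so that}\qquad N_i=R\otimes\delta U'_{i+1}.
\]
The $m$th graded piece is then quasi-isomorphic to $\Sym^m_RN$. This proves \eqref{N:gen} and \eqref{N:ss}. The differentials are $R$-linear because they commute with the degree zero part of $A$, which surjects onto $R$.

For \eqref{N:stable}, let $H^\infty=\varinjlim_gH_*(\Gamma_g;F_g)$, so that $H(A)[\sigma^{-1}]=\CC[\sigma^{\pm1}]\otimes H^\infty$. The diagonal of $\Gamma_g$ and the coproduct of the exterior algebra make $H^\infty$ a commutative Hopf algebra. It is connected for the sum of the homological and exterior degrees, so it is a free graded commutative algebra by the Hopf--Leray theorem.

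We read off its generators from its character. Tensor the basis of Theorem~\ref{th:Kaw} with the sign representation and with $(\CC^r)^{\otimes n}$, and take coinvariants under the symmetric group. The class $\kappa_{j,n}$ is alternating and its degree has the parity of $n$. So the result has the character of a polynomial algebra with one generator of degree $2j+|\beta|-2$ and weight $-\beta$ for each pair $(j,\beta)$ such that $\kappa_{j,|\beta|}$ occurs in that theorem. It follows that $H^\infty\cong\Sym\bigl(\bigoplus_{i\geq0}P_i\bigr)$, equivariantly for $T$.

Choosing cycles that represent the generators, we get a $T$-equivariant quasi-isomorphism
\[
\CC[\sigma^{\pm1}]\otimes\Sym\Bigl(\bigoplus_{i\geq0}P_i\Bigr)\longrightarrow A[\sigma^{-1}],
\]
which identifies $R[\sigma^{-1}]$ with $\CC[\sigma^{\pm1}]\otimes\Sym P_0$. By construction $N$ is the relative cotangent complex of $A\to R$, shifted down by one. That complex commutes with localization and is invariant under quasi-isomorphism. Hence $N[\sigma^{-1}]\simeq R[\sigma^{-1}]\otimes\bigoplus_{i\geq1}P_i$. Consequently $E^1_k[\sigma^{-1}]$ and $H_k(A)[\sigma^{-1}]$ are free modules of the same finite rank over the domain $R[\sigma^{-1}]$, for every $k$. So all the localized differentials vanish.
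\end{proof}

Let $\cN$ be the complex of bundles on $X$ associated with $N$. For a complex of bundles $\cP$, we denote its cycles, boundaries and homology in degree $i$ by $\cZ_i(\cP)$, $\cB_i(\cP)$ and $\cH_i(\cP)$.

\begin{proposition}\label{prop:saturated}
Let $m\geq0$ and $g\geq2k+6$. Then $\cH_k(\Sym^m\cN)(g)$ is acyclic, and the natural map
\[
H_k(\Sym^m_RN)_g\longrightarrow H^0\bigl(X,\cH_k(\Sym^m\cN)(g)\bigr)
\]
is an isomorphism.
\end{proposition}

\begin{proof}
The case $m=0$ is clear. For $m\geq1$ it suffices to prove the same assertions for the tensor power $\cP=\cN^{\otimes m}$, of which $\Sym^m\cN$ is a direct summand. Write $\cB_i=\cB_i(\cN)$ and $\cH_i=\cH_i(\cN)$. By Proposition~\ref{prop:N}\eqref{N:stable}, the weights of $\cH_i$ are those of $P_i$. We make four observations.
\begin{itemize}
\item[(i)] Forgetting the action of $G$, the bundle $\cN_i(2i)$ is a direct sum of line bundles $\cO(a)$ with $a\geq0$. This is Proposition~\ref{prop:N}\eqref{N:gen}.
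\item[(ii)] The bundle $\cB_i(2i+4)$ is nonnegative. Indeed $\cB_i\subset\cN_i$, and $\cN_i$ is a sum of bundles $W\otimes\cO(-a)$ with $a\leq i+2$ and with the weights of $W$ in $[-a,a]^r$.
\item[(iii)] For $i\geq2$ the bundle $\cH_i(2i)$ is nonnegative, since $i+2\leq2i$.
\item[(iv)] The bundle $\cE=\cH_1(2)$ satisfies the hypotheses of Lemma~\ref{lem:acyclic}. Its weights have the required form, and it is a quotient of $(N_1)_2\otimes\cO$ because $N_1$ is generated in genus at most $2$.
\end{itemize}

Next we describe the boundaries of $\cN\otimes\cP'$, for any bounded below complex of bundles $\cP'$. Filter $\cN$ by the subcomplexes
\[
(\dots\to\cN_{i+1}\to\cB_i\to0)\subset(\dots\to\cN_{i+1}\to\cZ_i(\cN)\to0).
\]
The successive quotients are the bundles $\cH_i$, placed in degree $i$, and the cones of the identity maps of the $\cB_i$, placed in degrees $i+1$ and $i$. All the inclusions are injective on homology. By the K\"unneth formula they remain so after tensoring with $\cP'$. In a short exact sequence of complexes whose connecting maps vanish, the boundaries also form a short exact sequence. Hence $\cB_d(\cN\otimes\cP')$ has a finite filtration with quotients $\cH_i\otimes\cB_{d-i}(\cP')$ and $\cB_i\otimes\cP'_{d-i}$.

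By induction on $m$, the bundle $\cB_d(\cP)$ has a finite filtration with quotients
\[
\cH_{i_1}\otimes\dots\otimes\cH_{i_{s-1}}\otimes\cB_{i_s}\otimes\cN_{i_{s+1}}\otimes\dots\otimes\cN_{i_m},\qquad i_1+\dots+i_m=d.
\]
Each quotient has exactly \emph{one} factor $\cB_i$. By (i)--(iv), its twist by any $g\geq2d+4$ is a direct sum of bundles $\cE^{\otimes a}\otimes\cD$ with $\cD$ nonnegative. So $\cB_d(\cP)(g)$ is acyclic for $g\geq2d+4$, by Lemma~\ref{lem:acyclic}. In the same way $\cH_d(\cP)=\bigoplus\cH_{i_1}\otimes\dots\otimes\cH_{i_m}$ is acyclic after a twist by any $g\geq2d$. Therefore $\cZ_d(\cP)(g)$ is acyclic for $g\geq2d+4$.

For $g\geq2k+6$ it follows that the two sequences
\[
0\to\cZ_{k+1}(\cP)\to\cP_{k+1}\to\cB_k(\cP)\to0,\qquad0\to\cB_k(\cP)\to\cZ_k(\cP)\to\cH_k(\cP)\to0
\]
remain exact when we twist by $g$ and take global sections. So $H^0(X,\cH_k(\cP)(g))$ is the $k$th homology of the complex $H^0(X,\cP(g))$. Since $N$ consists of free $R$-modules, this complex is the genus $g$ part of $N^{\otimes m}$.
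\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th:top}}]
Let $g\geq2k+6$. A section of a bundle on $X$ is determined by its restriction to $\{\sigma\neq0\}$. So Proposition~\ref{prop:saturated} shows that $(E^1_d)_g$ injects into $E^1_d[\sigma^{-1}]$ for all $d\leq k$. The localized spectral sequence has no nonzero differentials. By induction on the page, every differential in genus $g$ whose target has degree at most $k$ therefore vanishes. Thus $(E^\infty_k)_g=(E^1_k)_g$, and $H_k(A)_g$ injects into $H_k(A)[\sigma^{-1}]$.

In other words, $H_k(\Gamma_g;F_g)\to H_k(\Gamma_{g'};F_{g'})$ is injective for all $g'\geq g$. If $r\geq n$, then $V(g)^{\otimes n}$ is the summand of $F_g$ with $\beta=(1^n,0^{r-n})$, compatibly with stabilization. This proves \eqref{it:inj}.

For \eqref{it:dim}, fix $\mu$ with $l(\mu)\leq g$ and take $r\geq\max(2,3k,\mu_1)$. Let $\cF=\bigoplus_m\cH_k(\Sym^m\cN)$. We have just seen that, as $G$-modules,
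\[
H_k(\Gamma_g;F_g)\cong H^0(X,\cF(g)),
\]
and $\cF(g)$ is acyclic. The fibre of $\cF$ at $x_0$ is the part of degree $k$ in the polynomial algebra on $\bigoplus_{i\geq1}P_i$. By \eqref{eq:psi}, the composition factors of $\cF(g)$ are therefore the $\cL_{\lambda^\dagger}$, with multiplicities $\psi_{k,\lambda}$. No partition is lost here, because $\psi_{k,\lambda}\neq0$ forces $\lambda_1\leq3k\leq r$. We now compare the multiplicities of $W_{\mu^\dagger}$ on the two sides, using \eqref{eq:Howe} on the left and Lemma~\ref{lem:char} on the right. This gives
\[
\dim H_k(\Gamma_g;V_\mu)=\sum_\lambda\psi_{k,\lambda}\int\bs\lambda\chi_\mu\,dm_g=\int\chi_\mu\Psi_k\,dm_g.\qedhere
\]
\end{proof}

\section{Smooth test functions: results and a conjecture}\label{sec:smooth}

The error term in Theorem~\ref{th:main}\eqref{it:char} is uniform in $\lambda$, and this lets us leave the space of polynomials. The passage from character sums to more general test functions is a standard one; see \cite{FLX,KU} for effective forms of Deligne's equidistribution theorem obtained in this way. Here we use it to retain the lower order terms.

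Put $\Delta=g(2g+1)=\dim\USp_{2g}$. For real $s>0$ and a class function $F$, let $\|F\|_{C^s}$ be the H\"older norm of its restriction to the maximal torus $(\R/2\pi\Z)^g$.

\begin{theorem}\label{th:smooth}
Let $g$ and $K$ be as in Theorem~\textup{\ref{th:main}}, and let $s>0$ with $s\neq\Delta/2$. For every class function $F$ of class $C^s$,
\[
\EE_q(F)=\sum_{k=0}^K(-1)^kq^{-k/2}\int F\,\Phi_k\,dm_g+O_{g,s}\Bigl(\|F\|_{C^s}\,q^{-(K+1)\min(1/2,\,s/\Delta)}\Bigr).
\]
\end{theorem}

\begin{proof}
Let $\mathcal R(F)$ be the difference between $\EE_q(F)$ and the sum on the right, and put $\eta=q^{-(K+1)/2}$. Clearly $|\mathcal R(F)|\ll\|F\|_\infty$.

Suppose that $Q$ is a trigonometric polynomial, invariant under the Weyl group, of degree at most $M\geq1$ in each variable. Then $Q$ is a linear combination of the $\chi_\lambda$ with $\lambda_1\leq M$. There are $O(M^g)$ of these, and each has $\dim V_\lambda=O(M^{g^2})$ by Weyl's dimension formula. Theorem~\ref{th:main}\eqref{it:char}, the Cauchy--Schwarz inequality and the orthonormality of characters give
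\[
|\mathcal R(Q)|\ll\eta\,\|Q\|_{L^2(m_g)}\Bigl(\sum_{\lambda_1\leq M}(\dim V_\lambda)^2\Bigr)^{1/2}\ll\eta\,M^{\Delta/2}\|Q\|_\infty.
\]
Assume that $\|F\|_{C^s}=1$. By Jackson's theorem and averaging over the Weyl group, there are such polynomials $Q_j$, of degree at most $2^j$, with $\|F-Q_j\|_\infty\ll2^{-js}$. For any $J\geq0$, writing $F=Q_0+\sum_{j=1}^J(Q_j-Q_{j-1})+(F-Q_J)$, we find that
\[
|\mathcal R(F)|\ll\eta\sum_{j=0}^J2^{j(\Delta/2-s)}+2^{-Js}.
\]
Choosing $2^J\asymp\eta^{-2/\Delta}$ bounds this by $O(\eta^{\min(1,2s/\Delta)})$.
\end{proof}

Following \cite{BHLR}, let $\mu_{q,g}$ be the probability measure on $[-2g,2g]$ given by the normalized traces of the curves of genus $g$ over $\F_q$, weighted by $1/\#\Aut_{\F_q}(C)$. Let $\nu_{q,g}$ be the difference between $\mu_{q,g}$ and its reflection in the origin. Let $\mathfrak f_g$ and $\mathfrak h_g$ be the densities of the images of $m_g$ and of $\chi_{(1,1,1)}\,m_g$ under the trace. The function $\mathfrak f_g$ is even and $\mathfrak h_g$ is odd.

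\begin{corollary}\label{cor:asym}
Let $g\geq3$, and let $f$ be a function of class $C^s$ on $[-2g,2g]$.
\begin{enumerate}
\item If $s>\Delta/(K+1)$, then
\[
\int f\,d\mu_{q,g}=\int f(\tau)\Bigl(\mathfrak f_g(\tau)-\frac{\mathfrak h_g(\tau)}{\sqrt q}\Bigr)d\tau+O_{g,s}\bigl(\|f\|_{C^s}\,q^{-1}\bigr).
\]
\item If $s>\Delta/(2K+2)$, then $\displaystyle\lim_{q\to\infty}\sqrt q\int f\,d\nu_{q,g}=-2\int f(\tau)\,\mathfrak h_g(\tau)\,d\tau$.
\end{enumerate}
In particular $\sqrt q\,\nu_{q,g}$ converges to $-2\mathfrak h_g$ in the sense of distributions.
\end{corollary}

\begin{proof}
Decreasing $s$ slightly if necessary, we may assume that $s\neq\Delta/2$. We have $\int f\,d\mu_{q,g}=\EE_q(f\circ e_1)/\EE_q(1)$ and $\EE_q(1)=1+O(q^{-1})$. Since $K\geq1$, Theorem~\ref{th:smooth} gives the formula in (1) with error $O(q^{-1}+q^{-(K+1)s/\Delta})$. This error is $O(q^{-1})$ in case (1) and $o(q^{-1/2})$ in case (2). For (2), apply the formula to $f(\tau)-f(-\tau)$.
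\end{proof}

\begin{remark}
The threshold in (2) is $2g+O(1)$. With only the first cohomology groups, that is with $K=1$, it would be $\Delta/4$, which is quadratic in $g$. Conjecture~5.5 of \cite{BHLR} asks for (2) with $f$ merely continuous. This would require control of the count at the scale of individual traces, which our method does not give. At that scale local factors intervene; see \cite{BLV,MY}.
\end{remark}

We end with the statement that we would most like to have. For $\lambda=(0)$, the correction $\phi_{k,\lambda^*}$ in Theorem~\ref{th:main}\eqref{it:coh} vanishes as long as $3k<2g+2$, in agreement with the stable range for constant coefficients. It is natural to expect that the same range works for all coefficients.

\begin{conjecture}\label{conj}
There is a constant $c$ such that Theorem~\textup{\ref{th:main}\eqref{it:coh}} holds for all $k\leq2g/3-c$.
\end{conjecture}

Our argument does not prove this. The slope $1/2$ enters at two places in the proof of Proposition~\ref{prop:saturated}. In observation (ii), generators of genus about $i$ can have weights as low as about $-2i$. In observations (i), (iii) and (iv), we allow a twist by $2$ for each unit of degree, which is what the generator of degree $1$ and genus $2$ costs. Both would have to be improved to reach slope $2/3$.

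\end{document}
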